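\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{amssymb}
\def\R{\mathbb{R}}
\def\B{\mathbb{B}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cP{\mathcal{P}}
\def\cS{\mathcal{S}}
\def\cY{\mathcal{Y}}
\def\ep{\varepsilon}
\def\bn{\mathbf{n}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\bf\LARGE Infinitely many solutions to the partitioning\\[1mm] problem for every mean curvature}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\footnotetext{\emph{Keywords}: constant mean curvature, free boundary, partitioning problem, doubling, Fekete points.}

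\vspace{5mm}

\begin{quote}
{\small\noindent{\bf Abstract}\hspace{0.1cm}
For every $H>0$ we construct embedded free boundary surfaces of constant mean curvature $H$ in the unit ball of $\R^3$, of every sufficiently large genus. The same holds in a generic smooth strictly convex body. We also prove that every closed $3$-manifold has an open and dense set of metrics that admit, for every $H>0$, infinitely many closed embedded surfaces of constant mean curvature $H$. These results follow from one theorem: a compact embedded two-sided minimal surface that is nondegenerate, or is fixed by a reflection, can be doubled with any prescribed positive mean curvature.}
\end{quote}

\section{Introduction}

A compact surface that separates a domain $\Omega\subset\R^3$ solves the \emph{partitioning problem} if its area is stationary among the surfaces that leave the same volumes on each side. This means that it has constant mean curvature (CMC) and \emph{free boundary}, that is, it meets $\partial\Omega$ orthogonally. We write $H$ for the average of the principal curvatures.

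In the unit ball $\B^3$ much is known when $H=0$. The only disk is the flat one, by Nitsche \cite{Nit}, and the only embedded annulus is the critical catenoid, see Parise and Zhu \cite{PZ}. Karpukhin, Kusner, McGrath and Stern \cite{KKMS} proved that every orientable topological type occurs. For a given $H>0$ the list of known solutions is much shorter. It contains spherical caps and pieces of Delaunay surfaces, see \cite{LS}. Cerezo, Fern\'andez and Mira \cite{CFM} found embedded non-rotational annuli that bifurcate from nodoids at a discrete set of values of $H$, and asked whether such annuli exist for each $H>0$. In other domains, variational methods give a solution that need not be embedded, see Struwe \cite{Str} and Sun, Wang and Zhou \cite{SWZ}.

There is a similar contrast in closed $3$-manifolds. Yau's conjecture that they contain infinitely many minimal surfaces was proved for generic metrics by Irie, Marques and Neves \cite{IMN}, and for all metrics by Song \cite{So}. For a given $H>0$, Zhou and Zhu \cite{ZZ} obtained one almost embedded CMC surface. Bellettini and Workman \cite{BW} obtained an embedded one when the Ricci curvature is positive, and Dey \cite{De} proved that the number of solutions tends to infinity as $H\to0$. The existence of just two solutions for each $H$ is known as the twin bubble conjecture, see \cite{Z2}.

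In this paper we obtain infinitely many embedded solutions for each $H>0$, in both settings. A compact minimal surface, closed or with free boundary, is \emph{nondegenerate} if the second variation of its area has trivial kernel. We call it a \emph{mirror} if some isometric involution of a neighborhood fixes it pointwise and exchanges its two sides.

\begin{theorem}\label{th:main}
Let $M$ be a smooth Riemannian $3$-manifold, with or without boundary. Let $\Sigma\subset M$ be a compact, connected, embedded, two-sided minimal surface with $\Sigma\cap\partial M=\partial\Sigma$, closed or with free boundary. Assume that $\Sigma$ is nondegenerate or is a mirror. Then, for every $H>0$ and every sufficiently large integer $n$, there is a compact connected surface $\Sigma_n\subset M$ such that:
\begin{enumerate}
\item $\Sigma_n$ is smooth and embedded.
\item $\Sigma_n$ has constant mean curvature $H$.
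\item $\Sigma_n\cap\partial M=\partial\Sigma_n$, and the intersection is orthogonal.
\item $\Sigma_n$ is made of two graphs over $\Sigma$ joined by $n$ catenoidal necks of size comparable to $1/n$. If $\Sigma$ is orientable, of genus $\gamma$ and with $b$ boundary components, then $\Sigma_n$ has genus $2\gamma+n-1$ and $2b$ boundary components.
\item As $n\to\infty$, $\Sigma_n$ converges to $\Sigma$ in the Hausdorff distance, and its area tends to $2|\Sigma|$.
\end{enumerate}
\end{theorem}

No assumption is made on the Morse index of $\Sigma$ or on the size of $H$. In the next two statements, open and dense refer to the $C^\infty$ topology, and strictly convex means positively curved.

\begin{corollary}\label{cor:convex}
For every $H>0$, the ball $\B^3$ contains embedded free boundary surfaces of constant mean curvature $H$, with two boundary components and any sufficiently large genus. The same is true in every smooth convex body with a plane of symmetry, and in every member of an open and dense set of smooth strictly convex bodies.
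\end{corollary}

\begin{corollary}\label{cor:closed}
Every closed $3$-manifold has an open and dense set of metrics, each of which admits, for every $H>0$, infinitely many closed embedded surfaces of constant mean curvature $H$.
\end{corollary}

Corollary \ref{cor:closed} is the CMC version of Yau's conjecture for generic metrics in dimension three. To our knowledge, the existence of infinitely many embedded solutions for every $H>0$ was not known for generic metrics, nor in $\B^3$.

The surfaces $\Sigma_n$ are doublings in the sense of Kapouleas and Yang \cite{KY}. Their Euclidean prototypes are the doubly periodic CMC surfaces that go back to Lawson \cite{La}; see also Ritor\'e \cite{Ri}. CMC doublings of the Clifford torus were constructed by Butscher and Pacard \cite{BP}. Doublings of more general minimal surfaces, with small $H$, were constructed by Pacard and Sun \cite{PS} and by Mazurowski \cite{Ma}. We describe the sheets by functions with logarithmic singularities, as in the linearized doubling of Kapouleas and McGrath \cite{Ka,KM}, and we separate inner and outer equations as in del Pino, Kowalczyk and Wei \cite{PKW}. The view of necks as electric charges appears in Traizet \cite{Tr}. Minimal doublings were obtained by optimizing over the necks in \cite{KKMS}, and through an electrostatic energy by Chu and Stern \cite{CS}. The last work is the closest in spirit to ours.

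The main difficulty for fixed $H$ is to balance $n$ necks with no symmetry. The gain in energy from moving one badly placed neck is no larger than the total nonlinear error. So an expansion of the energy does not locate a critical point. We avoid this by allowing each neck to carry a vertical \emph{dislocation}. The flux of a neck then becomes a free parameter, and a neck can be shrunk to nothing and grown again elsewhere, with an error proportional to its own flux. This is what is needed to apply the classical separation argument for Fekete points to the exact nonlinear energy.

The paper is organized as follows. In Section \ref{sec:2} we introduce the configurations of necks and a model energy. In Section \ref{sec:3} we prove that suitable perturbations of this energy have interior maxima. In Section \ref{sec:4} we construct the dislocated necks. In Section \ref{sec:5} we attach them to the two sheets and prove the results above. Section \ref{sec:6} contains some comments and open problems.

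\section{A family of neck configurations}\label{sec:2}

Fix $M$, $\Sigma$ and $H$. Constants depend only on these data, $a\lesssim b$ means $a\le Cb$, and $n$ is always large. Put
$$c=10^{-3},\quad \alpha=c/10,\quad d=n^{-1/2-c},\quad \bar\tau=n^{-1+c},\quad A=n^{30c},\quad \Lambda=\log n .$$
The Laplacian $\Delta$ of $\Sigma$ always carries the Neumann condition. We write $\delta=\dist(\cdot,\partial\Sigma)$, with $\delta\equiv1$ if $\Sigma$ is closed.

Fix a smooth radial probability density $\rho$ on $\R^2$ supported in $\{1/2\le|x|\le1\}$. Let $\Gamma$ be the radial function that vanishes for $|x|\ge1$ and whose Laplacian is $2\pi(\mathrm{Dirac}_0-\rho)$. For $|x|\le1/2$ we have $\Gamma=\log|x|+c_0$, with $c_0$ a constant. If $\delta(q)\geq3d$, we use normal coordinates $x$ at $q$ to define the probability measure $\rho_q=d^{-2}\rho(x/d)\,dx$ and the function $\Gamma_q=\Gamma(x/d)$ on $\Sigma$. Since $\Gamma_q$ is radial,
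\begin{equation}\label{gam}
\Delta\Gamma_q=2\pi(\mathrm{Dirac}_q-\rho_q)+O(1).
\end{equation}
Writing $\bar\varphi(q)=\int\varphi\,\rho_q$, we deduce that
\begin{equation}\label{mean}
\bar\varphi(q)=\varphi(q)-\frac1{2\pi}\int_\Sigma\Gamma_q\,\Delta\varphi+O(d^2\|\varphi\|_\infty).
\end{equation}
We will also use the standard two-dimensional estimates
\begin{equation}\label{osc}
|\bar\varphi(q)-\bar\varphi(q')|\lesssim\sqrt\Lambda\,\|\nabla\varphi\|_2,\qquad
\operatorname{osc}\varphi\lesssim\sqrt\Lambda\,\|\nabla\varphi\|_2+d^2\|\Delta\varphi\|_\infty .
\end{equation}
They follow from the Poincar\'e inequality on dyadic disks and from the local elliptic estimate at scale $d$.

For $\tau\geq0$ define
$$\vartheta(\tau)=\tau\Big(\log\frac{2d}{\tau}-c_0\Big),\qquad
\kappa(\tau)=\vartheta(\tau)-\tau\int_{\R^2}\Gamma\rho+\frac{Hd^2}{\pi}\int_{\R^2}\Gamma,\qquad K(\tau)=4\pi\int_0^\tau\kappa .$$

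\begin{definition}
A \emph{configuration} $P$ consists of points $p_1,\dots,p_n\in\Sigma$, at distance at least $3d$ from each other and from $\partial\Sigma$, and of \emph{fluxes} $\tau_1,\dots,\tau_n\in[0,\bar\tau]$, not all zero. With $\bar f_j=\bar f(p_j)$, its \emph{model energy} is
\begin{equation}\label{model}
\cE(P)=\min_{f\in H^1(\Sigma)}\Big\{\int_\Sigma\big(|\nabla f|^2-4Hf\big)+4\pi\sum_j\tau_j\big(\bar f_j+A\bar f_j^{\,2}\big)\Big\}-\sum_jK(\tau_j).
\end{equation}
We set $\cP=\{\cE\ge-n^{-1/2}\}$ and $\cP'=\{\cE>-2n^{-1/2}\}$.
\end{definition}

We abbreviate $\rho_j=\rho_{p_j}$, $\vartheta_j=\vartheta(\tau_j)$ and $\kappa_j=\kappa(\tau_j)$. The minimizer $f=f_P$ is unique, and it will approximate half the distance between the two sheets. It satisfies
\begin{equation}\label{EL}
\Delta f=2\pi\sum_j\sigma_j\rho_j-2H,\qquad \sigma_j:=\tau_j(1+2A\bar f_j),\qquad \sum_j\sigma_j=\frac{H|\Sigma|}{\pi}.
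\end{equation}
Testing this equation with $f$, and differentiating \eqref{model}, we get
\begin{equation}\label{value}
\cE=-\int_\Sigma|\nabla f|^2-4\pi A\sum_j\tau_j\bar f_j^{\,2}-\sum_jK(\tau_j),\qquad
\frac{\partial\cE}{\partial\tau_j}=4\pi\big(\bar f_j+A\bar f_j^{\,2}-\kappa_j\big).
\end{equation}
Note that $\sum_j|K(\tau_j)|\lesssim n^{-1+2c}\Lambda$. We measure the size of a configuration by
$$F=F(P)=\|f_P\|_\infty+\bar\tau,\qquad s=n^{3c}\sqrt F .$$

\begin{lemma}\label{lem:model}
Let $P\in\cP'$ and $f=f_P$. Then:
\begin{enumerate}
\item $\sigma_j=\tau_j(1+o(1))$, $F\le n^{-1/5}$ and $\|f\|_{C^{1,\alpha}}\le s$.
\item $|(\bar f_j-\kappa_j)-(f(p_j)-\vartheta_j)|\lesssim A\bar\tau F$.
\item If $\tilde P$ is obtained from $P$ by changing one flux, then $\|f_{\tilde P}-f\|_\infty\lesssim\bar\tau\Lambda$ and $|\cE(\tilde P)-\cE(P)|\lesssim\bar\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
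By \eqref{value}, $\int|\nabla f|^2+A\sum\tau_j\bar f_j^{\,2}\lesssim n^{-1/2}$. Let $T=\sum\tau_j$. By \eqref{EL} and Cauchy-Schwarz, $|T-H|\Sigma|/\pi|\lesssim(AT)^{1/2}n^{-1/4}$, so $T=H|\Sigma|/\pi+o(1)$. Hence $|\bar f_j|\lesssim n^{-1/4}$ for some $j$, and by \eqref{osc} we have $|\bar f_j|\lesssim\sqrt\Lambda\,n^{-1/4}$ for all $j$. This gives the assertion on $\sigma_j$, and $|\Delta f|\lesssim\bar\tau/d^2=n^{3c}$. Now \eqref{osc} gives $F\le n^{-1/5}$. The local elliptic estimate at scale $r=n^{-3c/2}\sqrt F\geq d$ gives
$$\|f\|_{C^{1,\alpha}}\lesssim r^{-1-\alpha}F+r^{1-\alpha}n^{3c}\lesssim n^{3c/2+\alpha}\sqrt F .$$
This proves (1). Item (2) follows from \eqref{mean} and \eqref{EL}, because $|\sigma_j-\tau_j|\lesssim A\bar\tau F$ and $d^2\le\bar\tau\le F$.

For (3), let $\tau_j$ be the flux that changes. The difference $\varphi=f_{\tilde P}-f$ solves
$$-\Delta\varphi+4\pi A\sum_i\tilde\tau_i\bar\varphi_i\rho_i=2\pi(\tau_j-\tilde\tau_j)(1+2A\bar f_j)\rho_j .$$
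Since $\sum\tilde\tau_i\gtrsim1$, we obtain from \eqref{osc}, and by testing with $\varphi$, that
$$\max_i\bar\varphi_i^{\,2}\lesssim\Lambda\Big(\|\nabla\varphi\|_2^2+A\sum_i\tilde\tau_i\bar\varphi_i^{\,2}\Big)\lesssim\Lambda\bar\tau\max_i|\bar\varphi_i| .$$
Thus $|\bar\varphi_i|\lesssim\Lambda\bar\tau$, $\|\nabla\varphi\|_2\lesssim\sqrt\Lambda\,\bar\tau$ and $d^2|\Delta\varphi|\lesssim\bar\tau$. By \eqref{osc}, $\|\varphi\|_\infty\lesssim\bar\tau\Lambda$. The bound on $\cE$ follows by integrating its derivative in \eqref{value}.
\end{proof}

For later use we record that, on $\cP'$,
\begin{equation}\label{sizes}
n^{3c}d=\bar\tau/d\le n^{-c}s,\qquad As\le n^{-1/20}.
\end{equation}

Let $G$ be the Neumann Green function of $\Sigma$, with mean zero and with $\Delta G(\cdot,y)=2\pi(\mathrm{Dirac}_y-1/|\Sigma|)$. Reflection in isothermal charts gives
$$G(x,y)=\log\dist(x,y)+\log\big(\dist(x,y)+\delta(x)+\delta(y)\big)+O(1).$$
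Denoting integration against a measure by substitution, we have
\begin{equation}\label{green}
|G(\cdot,\rho_q)|\lesssim\Lambda,\qquad G(\rho_q,\rho_q)=\log d+\log\delta(q)+O(1).
\end{equation}
Let $\sigma_j'$ be any numbers with sum $H|\Sigma|/\pi$, with $\sigma_j'=0$ when $\tau_j=0$. We insert the inequality $\tau(x+Ax^2)\ge\sigma'x-(\sigma'-\tau)^2/(4A\tau)$ in \eqref{model} and minimize over $f$. This gives
\begin{equation}\label{dual}
\cE(P)\ge2\pi\sum_{i,k}\sigma_i'\sigma_k'\,G(\rho_i,\rho_k)-\frac\pi A\sum_{\tau_j>0}\frac{(\sigma_j'-\tau_j)^2}{\tau_j}-\sum_jK(\tau_j),
\end{equation}
with equality when $\sigma'=\sigma$.

\begin{lemma}\label{lem:nonempty}
The set $\cP$ is compact and not empty.
\end{lemma}

\begin{proof}
The function $\cE$ is continuous. It tends to $-\infty$ when all the fluxes tend to zero, as one sees by taking $f$ constant. So $\cP$ is compact.

Let $r=n^{-1/2+c/4}$ and take a maximal $r$-separated subset of $\{\delta\ge r\}$. It has fewer than $n$ points, and its Voronoi cells have diameter $O(r)$. Give each point the flux $H/\pi$ times the area of its cell, which is less than $\bar\tau$. Complete the configuration with points of zero flux; there is room for them because $nd^2\to0$. The density $\nu=2\pi\sum\tau_j\rho_j-2H$ is $O(n^{3c})$ and has mean zero on each cell. By the Poincar\'e inequality, $|\int\nu\varphi|\lesssim rn^{3c}\|\nabla\varphi\|_2$ for all $\varphi$. Hence \eqref{model} gives $\cE\ge-Cn^{-1+7c}$.
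\end{proof}

\section{The balancing problem}\label{sec:3}

The true energy of our surfaces will be compared with $\cE$ only through its derivatives with respect to the fluxes. In this section we show that this suffices to find a critical point.

\begin{proposition}\label{pro:max}
Let $E:\cP'\to\R$ be continuous and independent of the positions of the points of zero flux. Assume that, whenever $\tau_j>0$, it is differentiable in $\tau_j$ and
\begin{equation}\label{hyp}
\Big|\frac{\partial(E-\cE)}{\partial\tau_j}\Big|\le n^{-2c}F .
\end{equation}
Let $P$ maximize $E$ on $\cP$. Then:
\begin{enumerate}
\item $1/n\lesssim\tau_j\lesssim1/n$ for all $j$, $\|f_P\|_\infty\lesssim\Lambda/n$ and $\cE(P)\ge-C\Lambda/n$.
\item The points $p_j$ are at distance more than $10d$ from each other and from $\partial\Sigma$.
\end{enumerate}
In particular, all the inequalities that define $\cP$ are strict at $P$.
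\end{proposition}

\begin{proof}
Put $f=f_P$ and $\ep=n^{-2c}(\|f\|_\infty+\bar\tau\Lambda)$. No modification of $P$ can increase both $\cE$ and $E$, since the new configuration would lie in $\cP$.

\emph{Step 1: consequences of maximality.} We first vary one flux slightly. From \eqref{value}, \eqref{hyp} and $AF^2\lesssim\ep$ we get
\begin{equation}\label{match}
\bar f_j\le\kappa_j+C\ep\quad\text{if }\tau_j<\bar\tau,\qquad \bar f_j\ge\kappa_j-C\ep\quad\text{if }\tau_j>0 .
\end{equation}
Call a point $q$ \emph{free for $j$} if it is at distance at least $3d$ from $\partial\Sigma$ and from the $p_i$ with $i\neq j$. Define
$$U_j=f-\sigma_jG(\cdot,\rho_j),\qquad\Phi_j(q)=\bar U_j(q)+\frac{\sigma_j}2G(\rho_q,\rho_q).$$
Let $\tau_j>0$ and let $q$ be free for $j$. We lower $\tau_j$ to zero, move $p_j$ to $q$, and restore the flux. Call the result $\tilde P$. By Lemma \ref{lem:model}(3), this path stays in $\cP'$, and $n^{-2c}F\lesssim\ep$ along it. So $E-\cE$ changes by $O(\tau_j\ep)$. On the other hand, $U_j$ differs from $\sum_{i\ne j}\sigma_iG(\cdot,\rho_i)$ by a constant. Applying \eqref{dual} to $\tilde P$, with the numbers $\sigma_i$ of $P$, we get
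$$\cE(\tilde P)-\cE(P)\ge4\pi\sigma_j\big(\Phi_j(q)-\Phi_j(p_j)\big).$$
Since $\cE$ and $E$ cannot both increase,
\begin{equation}\label{move}
\Phi_j(q)\le\Phi_j(p_j)+C\ep .
\end{equation}

Let $\tau_*$ be the smallest flux, with index $j_*$, and put $t_*=\tau_*\log(1/\tau_*)$. By \eqref{EL}, $\tau_*\lesssim1/n$. We claim that
\begin{equation}\label{free}
\bar f(q)\le C(t_*+\ep)\quad\text{for every $q$ that is free for $j_*$.}
\end{equation}
If $\tau_*>0$ this follows from \eqref{move}, \eqref{green} and \eqref{match}. If $\tau_*=0$, moving $p_{j_*}$ to $q$ gives another maximizer, and we apply \eqref{match} to it.

\emph{Step 2: a mean value inequality.} Fix a finite isothermal atlas of $\Sigma$. In boundary charts we extend functions by even reflection. Let $\mathfrak m_x$ denote the average over the coordinate circle of radius $n^{-1/2}=n^cd$ centered at $x$. Suppose that $\Delta\varphi\ge2\pi\sum_{i\in I}\sigma_i\rho_i-C$ for some set of indices $I$. Then Jensen's formula gives
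\begin{equation}\label{jensen}
\mathfrak m_x\varphi\ge\varphi(x)+\frac{c\Lambda}2\sum_{i\in I,\ \dist(p_i,x)\le10d}\sigma_i-\frac Cn .
\end{equation}

\emph{Step 3: proof of (1).} Put $B=t_*+\ep+1/n$, and let $x$ be a maximum point of $f$. By \eqref{jensen}, the points $p_i$ within distance $10d$ of $x$ have total flux $O(1/(n\Lambda))$. So $d^2|\Delta f|\lesssim1/n$ on the disk $D(x,9d)$. The Harnack inequality for $\max f-f$ then gives $f\ge\max f-C/n$ on $D(x,8d)$.

Choose $q$ with $\dist(q,x)\le3d$ and $\delta(q)\ge3d$. If $q$ is free for $j_*$, we apply \eqref{free}. Otherwise some $p_i$ lies within $6d$ of $x$. Its flux is $O(1/(n\Lambda))$, so $\bar f_i\le C(1/n+\ep)$ by \eqref{match}. In both cases $\max f\le CB$. Since $\kappa_j\ge\tau_j\Lambda/3-Cd^2$, the second inequality in \eqref{match} now gives
\begin{equation}\label{taub}
\tau_j\Lambda\lesssim B\quad\text{for all }j.
\end{equation}

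By \eqref{EL} and the Hopf lemma, $f$ attains its minimum within distance $d$ of some $p_j$ with $\tau_j>0$. On $D(p_j,2d)$ we have $d^2|\Delta f|\lesssim B$, and $\bar f_j\ge-CB$ by \eqref{match}. The Harnack inequality for $CB-f$ gives $\min f\ge-C'B$. Thus $\|f\|_\infty\lesssim B$. We absorb the term $n^{-2c}\|f\|_\infty$ contained in $\ep$, and obtain
$$\|f\|_\infty\lesssim B\lesssim t_*+1/n\lesssim\Lambda/n,\qquad\ep\lesssim1/n .$$
By \eqref{taub}, all fluxes are $O(1/n)$. By \eqref{EL} the largest one is at least $1/(Cn)$. So \eqref{taub} also gives $t_*\gtrsim\Lambda/n$, and hence $\tau_*\gtrsim1/n$. Finally, $\int|\nabla f|^2\lesssim\|f\|_\infty$ by \eqref{EL}, so $\cE(P)\ge-C\Lambda/n$ by \eqref{value}.

\emph{Step 4: proof of (2).} Fix $j$ and let $\Psi=U_j+\frac12\sigma_j\log(\delta+d)$. In a boundary chart $\delta$ is comparable to the distance to a line. Therefore
$$\mathfrak m_x\log(\delta+d)\ge\log(\delta(x)+n^{-1/2})-C .$$
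We combine this with \eqref{jensen} for $U_j$ and with item (1). It follows that
\begin{equation}\label{gap}
\Psi(x)\le\max\Psi-\frac{\Lambda}{Cn}
\end{equation}
whenever $x$ is within distance $10d$ of $\partial\Sigma$ or of some $p_i$, $i\ne j$. In particular, the maximum points of $\Psi$ are free for $j$. At every free point, \eqref{mean} and \eqref{green} give
$$\Phi_j=\Psi+\tfrac12\sigma_j\log d+O(1/n).$$
So \eqref{move} implies $\Psi(p_j)\ge\max\Psi-C/n$. Hence \eqref{gap} fails at $p_j$, which proves (2).
\end{proof}

\section{Dislocated necks}\label{sec:4}

\subsection{The functional}
Extend the unit normal of $\Sigma$ to a unit vector field tangent to $\partial M$. Its flow gives coordinates $(y,h)\in\Sigma\times(-h_0,h_0)$, in which $\partial M=\{y\in\partial\Sigma\}$. If $\Sigma$ is a mirror, we choose them so that the involution is $h\mapsto-h$. The metric is $g_\Sigma+dh^2$ along $h=0$. By minimality, the volume element is $\partial_h\mathsf v\,dA\,dh$ for a function $\mathsf v(y,h)=h+O(h^3)$.

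For a small function $u$ on $\Sigma$, let
$$\cF^\pm(u)=\mathrm{Area}(\mathrm{graph}\,u)\mp2H\int_\Sigma\mathsf v(y,u)\,dA .$$
Its Lagrangian has the form
\begin{equation}\label{lag}
\ell^\pm=1\mp2Hu+\tfrac12|\nabla u|^2+u\langle\mathbf b,\nabla u\rangle+\tfrac12\mathsf qu^2+O\big((|u|+|\nabla u|)^3\big),
\end{equation}
with $\mathbf b$ and $\mathsf q$ smooth. Let $\cY$ be the space of functionals
$$\zeta\mapsto\int_\Sigma\big(\langle Z,\nabla\zeta\rangle+z\zeta\big)+\int_{\partial\Sigma}z'\zeta,$$
normed by the infimum of $\|Z\|_{C^\alpha}+\|z\|_\infty+\|z'\|_{C^\alpha}$. The first variation of $\cF^\pm$ is
\begin{equation}\label{first}
D\cF^\pm(u)=\cL u\mp2H+\cN^\pm(u)\in\cY .
\end{equation}
Here $\cL$ is the second variation of area, and $\cL+\Delta$ has only terms of order zero, in $\Sigma$ and on $\partial\Sigma$. On the ball $\|u\|_{C^{1,\alpha}}\le2s$, the remainder $\cN^\pm$ has norm $O(s^2)$ and Lipschitz constant $O(s)$. If $\Sigma$ is nondegenerate, $\cL:C^{1,\alpha}(\Sigma)\to\cY$ is an isomorphism, by Schauder theory in divergence form.

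Fix a smooth odd function $\beta$ with $\beta(k)=1/2$ for $k\ge1/2$. From now on, points of zero flux are ignored.

\begin{definition}\label{def:disl}
A \emph{dislocated surface} consists of two graphs $h^\pm$ over the complement of small disks around the $p_j$ and, for each $j$, of two numbers $a_j^\pm$ and an annulus in $\Sigma\times\R$, called the \emph{core}. If $(y,k)$ are the coordinates of $\Sigma\times\R$, the two ends of the core lie in $\{\pm k>\tau_j/2\}$, and they continue the graphs $h^\pm$ after a vertical translation by $a_j^\pm$. The \emph{dislocation} is $J_j=a_j^+-a_j^-$.
\end{definition}

To a point $(y,k)$ of the $j$-th core we assign the height
\begin{equation}\label{height}
h=k+\tfrac12(a_j^++a_j^-)+\beta(k/\tau_j)J_j .
\end{equation}
We measure the area of the core using the coefficients of the metric of $M$ at $(y,h)$, but with $dk$ in place of $dh$. Define
\begin{equation}\label{func}
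\cF=\mathrm{Area}-2H\int\mathsf v(y,h)\,dA(y)+\sum_jW(\tau_j,J_j),\quad W(\tau,J)=2\pi\tau J\Big(1+2A\kappa(\tau)+\frac{AJ}2\Big).
\end{equation}
Here $dA(y)$ is the signed area form of the projection to $\Sigma$, positive on the upper graph and negative on the lower one. The leading term of $W$ is the signed area of a cylinder of radius $\tau$ and height $J$. The terms with $A$ play the role of an augmented Lagrangian.

The value of $\cF$ does not depend on parametrizations, on where the cores end, or on the points $p_j$. It depends on $\tau_j$ only through \eqref{height} and $W$. If all the $J_j$ vanish, we have a surface in $M$, and $\cF$ is its area minus $2H$ times the signed volume it encloses.

\subsection{The inner problem}
We now fix a configuration in $\cP'$ and one of its necks $(p,\tau)$, with $0<\tau\le\bar\tau$. We use normal coordinates $x$ at $p$, and write $r=|x|$. Consider the catenoid and its unit normal,
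$$Y=(\cosh t\,e^{i\theta},\,t),\qquad N=(-\operatorname{sech}t\,e^{i\theta},\,\tanh t).$$
We fix the following smooth objects.
\begin{itemize}
\item A vector field $\bn$ along $Y$, with the symmetries of the catenoid, such that $\langle\bn,N\rangle>0$, $\bn=N$ for $|t|\le1$, and $\bn=(0,0,\pm1)$ for $\pm t\ge2$.
\item The functions $\psi_i=\chi_0(t)N_i$, $i=1,2,3$, where $\chi_0\geq0$ is a nonzero even function supported in $|t|\le1$.
\item A function $\chi(t)$ equal to $0$ for $t\le2$ and to $1$ for $t\ge3$.
\item A function $\eta(r)$ equal to $1$ for $r\le1/2$ and to $0$ for $r\ge1$.
\end{itemize}
Each end $\{\pm t\geq2\}$ is identified with a planar region by $x=\tau\cosh t\,e^{i\theta}$.

The data of the inner problem are two functions $u^\pm$ on $\Sigma$ and a number $\omega$, with
\begin{equation}\label{data}
\|u^\pm\|_{C^{1,\alpha}}\le2s,\qquad|\omega|\le s .
\end{equation}
The unknown is a function $v$ on the cylinder $\R\times\mathbb S^1$, with the norm
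$$\|v\|=\sup_te^{-\alpha|t|}\|v\|_{C^{1,\alpha}([t-1,t+1]\times\mathbb S^1)}.$$
Functionals on the cylinder are measured as in $\cY$, with the same weight.

We put $a^\pm=u^\pm(p)\mp\vartheta(\tau)$. As the core we take the part $\cosh t\le20$ of
\begin{equation}\label{core}
\tau(Y+\phi\,\bn),\qquad\phi=v+\sum_\pm\pm\chi(\pm t)\,\frac{u^\pm-u^\pm(p)}\tau .
\end{equation}
For $r\ge\tau\cosh3$ we take the graphs
\begin{equation}\label{graphs}
h^\pm=u^\pm\pm w^\pm,\qquad w^\pm=\tau\big(\Gamma_p+\eta(r/d)V^\pm\big),
\end{equation}
where $V^\pm$ is the restriction of $|t|-\log(2\cosh t)+v$ to the corresponding end. By the definition of $\vartheta$, \eqref{core} and \eqref{graphs} agree where both apply. Moreover, $h^\pm=u^\pm$ for $r\ge d$.

Let $\zeta$ be a function on $\Sigma$ that is constant on $\{r\le20\tau\}$. We vary $h^\pm$ by $\zeta$ and $a^\pm$ by $\zeta(p)$, for one choice of sign, and keep the core fixed. In the resulting variation of $\cF$ we replace $\partial_JW$ by $2\pi\tau(1+\omega)$, and we subtract $D\cF^\pm(u^\pm)\zeta$. The contribution of this neck is
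\begin{equation}\label{S}
S^\pm(\zeta)=\big(\pm2\pi\tau(1+\omega)+e^\pm\big)\zeta(p)+\int_{20\tau\le r\le d}\big(\langle\pm\nabla w^\pm+Z^\pm,\nabla\zeta\rangle+z^\pm\zeta\big)\,dx .
\end{equation}
The number $e^\pm=O(\tau^2)$ comes from the region $r\le20\tau$. The field $\pm\nabla w^\pm+Z^\pm$ is the difference between the values of $\partial\ell^\pm/\partial(\nabla u)$ at $h^\pm$ and at $u^\pm$, and $z^\pm$ is the same difference for $\partial\ell^\pm/\partial u$. In these formulas $\ell^\pm$ is written with respect to $dx$.

Next, for a test function $\zeta$ on the cylinder supported in $\{\tau\cosh t\le d/4\}$, let
\begin{equation}\label{I}
I(\zeta)=\frac1{\tau^2}\Big(\frac{d}{d\epsilon}\Big|_0\cF(\phi+\epsilon\zeta)-\sum_\pm D\cF^\pm(u^\pm)\big(\pm\tau\chi(\pm t)\zeta\big)\Big).
\end{equation}
Outside the core, this variation adds $\pm\epsilon\tau\zeta$ to $h^\pm$. If $\zeta$ is supported in $\pm t\ge3$, then
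$$I(\zeta)=\int\Big(\langle\nabla V^\pm,\nabla\zeta\rangle\pm\frac{\eta(2r/d)}\tau\big(\langle Z^\pm,\nabla\zeta\rangle+z^\pm\zeta\big)\Big)\,dx .$$
We use this last formula to extend $I$ to the whole cylinder. With $\zeta_0=\eta(r/(40\tau))$, the \emph{inner problem} for $(v,\lambda)$, $\lambda\in\R^3$, is
\begin{equation}\label{inner}
I=\sum_i\lambda_i\psi_i,\qquad\tau^{-1}S^\pm(\zeta_0)=0,\qquad\int v\,\psi_i\,dt\,d\theta=0\quad(i=1,2,3).
\end{equation}

\begin{lemma}\label{lem:inner}
Problem \eqref{inner} has a unique solution in a fixed small ball. It satisfies $\|v\|+|\lambda|\lesssim s$, and it is a Lipschitz function of $(u^+,u^-,\omega)$ with constant $O(1)$. The constants do not depend on $\tau$.
\end{lemma}

\begin{proof}
We compare \eqref{inner} with the Euclidean problem, in which the metric is flat, $H$, $u^\pm$ and $\omega$ vanish, and there is no cutoff. That problem asks that $Y+v\bn$ be minimal modulo the $\psi_i$, with vertical flux $2\pi$ on both ends. It is solved by $(v,\lambda)=0$. It is smooth in our norms, since on the ends its nonlinear terms are at least cubic in the slope.

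We claim that its linearization is invertible. Up to a positive factor, the differential operator is $\partial_t^2+\partial_\theta^2+2\operatorname{sech}^2t$, acting on $\hat v=\langle\bn,N\rangle v$. As $0<\alpha<1$, it is Fredholm of index $2$. We have added three unknowns and five equations, so the total index is zero. Consider an element of the kernel. The flux conditions say that $\int(N_3\,\partial_t\hat v-\hat v\,\partial_tN_3)\,d\theta$ vanishes on both ends. So pairing the equation with $N_3$ gives $\lambda_3=0$. Pairing it with $N_1$ and $N_2$, which decay like $e^{-|t|}$, gives $\lambda_1=\lambda_2=0$. By separation of variables, $\hat v$ is a combination of $N_1,N_2,N_3$ and $1-t\tanh t$. The flux conditions exclude the last function, and the orthogonality conditions exclude the others. This proves the claim.

It remains to check that \eqref{inner} differs from the Euclidean problem by terms with three properties: their size is $O(s)$, their Lipschitz constant in $v$ is $O(s)$, and their Lipschitz constant in the data is $O(1)$. The lemma then follows from the contraction principle.

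On $|t|\le5$ we have $\phi-v=O(s)$ in $C^{1,\alpha}$. After rescaling by $1/\tau$, the Lagrangian differs from the Euclidean area by $O(|a^+|+|a^-|+\tau)=O(s)$, together with its derivatives. The subtracted term in \eqref{I} is also $O(s)$. This covers the flux conditions as well.

On the ends, let $\pm Z_0=\pm\big((1+|\nabla w|^2)^{-1/2}-1\big)\nabla w$ be the Euclidean value of $Z^\pm$, where $w=w^\pm$. By \eqref{lag},
\begin{equation}\label{Zz}
|Z^\pm\mp Z_0|\lesssim s|\nabla w|+|w|,\qquad z^\pm=\pm\langle\mathbf b,\nabla w\rangle+O\big(|w|+s|\nabla w|+|\nabla w|^2\big).
\end{equation}
In the coordinates $(t,\theta)$, the terms $Z^\pm$ and $z^\pm$ enter $I$ with the factors $r/\tau$ and $r^2/\tau$. For $\|v\|\le1$ and $r\le d$ we have
$$\frac r\tau|\nabla w|\lesssim e^{\alpha|t|},\qquad\frac r\tau|w|\lesssim d\,e^{\alpha|t|}.$$
Since $d\le s$, both contributions have weighted norm $O(s)$. The cutoff of $Z_0$ takes place where $e^{-|t|}\lesssim\tau/d\le s$, so it contributes $O(s)$ too. The quantities in \eqref{Zz} are smooth functions of $(x,u,\nabla u,w,\nabla w)$ that vanish when $(w,\nabla w)=0$. Hence the same computation gives the H\"older bounds at scale $r$ and the two Lipschitz bounds.
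\end{proof}

For this solution, $S^\pm(\zeta)=0$ whenever $\zeta$ is supported in $\{r\le d/4\}$. Indeed, $\zeta$ is a multiple of $\zeta_0$ plus a function supported in $\{r\ge20\tau\}$, where the $\psi_i$ vanish. So we may regard $S^\pm$ as an element of $\cY$ supported in $\{d/4\le r\le d\}$.

\begin{lemma}\label{lem:source}
We have $S^\pm=\pm2\pi\tau(1+\omega)\rho_p+R^\pm$, where $R^\pm$ is represented by coefficients supported in $\{r\le d\}$, with norm $O(s^2)$ in $\cY$. These coefficients are Lipschitz in $(u^+,u^-,\omega)$ with constant $O(s)$, and they tend to zero as $\tau\to0$.
\end{lemma}

\begin{proof}
Let $\mu=(\tau/d)^{1-\alpha}$. By \eqref{sizes}, $d^{-\alpha}\mu\le s$. On $\{d/8\le r\le d\}$, the quantities $\nabla w^\pm-\tau\nabla\Gamma_p$, $Z^\pm$ and $d\cdot z^\pm$ are $O(\mu s)$, in H\"older norms scaled by $d$. The term $\tau\nabla\Gamma_p$ in \eqref{S} gives $\pm2\pi\tau\rho_p$. Multiplying test functions by a cutoff that vanishes for $r\le d/8$ and is $1$ for $r\ge d/4$, we see that $T=S^\pm\mp2\pi\tau\rho_p$ is the divergence of a field of size $\mu s$ plus a function of size $\mu s/d$.

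A bounded function of mean zero on a disk of radius $d$ is the divergence of a field that vanishes on the boundary, depends linearly on the function, and has scaled H\"older norm at most $Cd$ times its supremum. So $T-T(1)\rho_p$ has norm $O(d^{-\alpha}\mu s)=O(s^2)$ in $\cY$.

By \eqref{S}, $T(1)=\pm2\pi\tau\omega+e^\pm+\int z^\pm dx$. We use \eqref{Zz}, and integrate the term $\langle\mathbf b,\nabla w\rangle$ by parts. This gives
$$\Big|e^\pm+\int z^\pm dx\Big|\lesssim\tau^2\log\frac d\tau+\int\big(|w|+s|\nabla w|+|\nabla w|^2\big)\,dx\lesssim d^2(\mu s+\mu^2).$$
Since $\rho_p$ has density $O(d^{-2})$, this proves the bound on $R^\pm$. For differences, Lemma \ref{lem:inner} and the same estimates give a Lipschitz constant $O(d^{-\alpha}\mu)$. All these bounds tend to zero with $\tau$.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:5}

\subsection{The outer problem}
Let $P\in\cP'$. We look for $u^\pm=m\pm(f_P+\varphi)$ such that
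\begin{equation}\label{outer}
D\cF^\pm(u^\pm)+\sum_jS_j^\pm=0\quad\text{in }\cY .
\end{equation}
The dislocation of the $j$-th neck is
\begin{equation}\label{J}
J_j=2\big(f_P(p_j)+\varphi(p_j)-\vartheta_j\big).
\end{equation}
In its inner problem we take $\omega_j=A(2\kappa_j+J_j)$, so that $2\pi\tau_j(1+\omega_j)$ is the true value of $\partial_JW$. By Lemma \ref{lem:model}(2),
\begin{equation}\label{omega}
\omega_j=2A\bar f_j+2A\varphi(p_j)+O(A^2\bar\tau F),
\end{equation}
and the error does not depend on $(m,\varphi)$. Let $\|\varphi\|_*=\|\varphi\|_{C^{1,\alpha}}+\sqrt A\,\|\varphi\|_\infty$.

\begin{lemma}\label{lem:linear}
The operator $\cL_P\varphi=\cL\varphi+4\pi A\sum_j\tau_j\varphi(p_j)\rho_j$ is an isomorphism from $C^{1,\alpha}(\Sigma)$ onto $\cY$, and $\|\varphi\|_*\lesssim A^\alpha\|\cL_P\varphi\|_\cY$.
\end{lemma}

\begin{proof}
The estimate holds for $-\Delta+4HA$. To see this, multiply the metric by $A$. The operator becomes $-\Delta+4H$ on a surface of uniformly bounded geometry, and the right-hand side is multiplied by $O(A^{-1/2})$. Then one applies the exponential decay of the Green function and the local Schauder estimates.

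We show that $\cL_P$ is a small perturbation of this operator. By interpolation,
$$\|(\cL+\Delta)\varphi\|_\cY\lesssim\|\varphi\|_{C^\alpha}\lesssim A^{-(1-\alpha)/2}\|\varphi\|_* .$$
By \eqref{EL}, the rest of the difference is
$$4\pi A\sum_j\tau_j(\varphi(p_j)-\varphi)\rho_j+2A\varphi\,\Delta f_P-8\pi A^2\varphi\sum_j\tau_j\bar f_j\rho_j .$$
Write $\varphi\Delta f_P=\dv(\varphi\nabla f_P)-\langle\nabla\varphi,\nabla f_P\rangle$. The three terms have norms at most $C\|\varphi\|_*$ times $An^{3c}d$, $As$ and $A^2n^{3c}F$, respectively. By \eqref{sizes} these factors are $O(n^{-1/20})$. All the errors remain $o(1)$ after multiplication by $A^\alpha$, so a Neumann series completes the proof.
\end{proof}

\begin{proposition}\label{pro:outer}
Equation \eqref{outer} has a unique solution with $\|m\|_{C^{1,\alpha}}+\|\varphi\|_*\le n^cs^2$, where we require $m=0$ in the mirror case. It satisfies
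\begin{equation}\label{accuracy}
\|\varphi\|_\infty\le n^{-8c}F .
\end{equation}
\end{proposition}

\begin{proof}
On this ball \eqref{data} holds, by \eqref{sizes} and \eqref{omega}. Put $Q^\pm=\cN^\pm(u^\pm)+\sum_jR_j^\pm$. By \eqref{EL}, \eqref{first}, \eqref{omega} and Lemma \ref{lem:source}, the half sum and the half difference of the equations \eqref{outer} are
$$\cL m=-\tfrac12(Q^++Q^-),\qquad\cL_P\varphi=-\tfrac12(Q^+-Q^-)-(\cL+\Delta)f_P+T_0 .$$
Here $T_0$ comes from the error in \eqref{omega}, and its norm is $O(n^{3c}A^2\bar\tau F)=O(s^2)$. Also, $\|(\cL+\Delta)f_P\|_\cY\lesssim F^{1-\alpha}\le s^2$.

The coefficients of the $R_j^\pm$ have disjoint supports. So $\|Q^\pm\|_\cY\lesssim s^2$, and $Q^\pm$ has Lipschitz constant $O(\sqrt A\,s)$ in $(m,\varphi)$. If $\Sigma$ is nondegenerate, we invert $\cL$ and $\cL_P$. We obtain a contraction whose values have norm $O(A^\alpha s^2)=o(n^cs^2)$.

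If $\Sigma$ is a mirror and $m=0$, the inner solutions are symmetric under $t\mapsto-t$, by uniqueness. Then $Q^-=-Q^+$, the first equation holds trivially, and we only invert $\cL_P$.

In both cases, $\|\varphi\|_\infty\le n^cs^2/\sqrt A=n^{-8c}F$.
\end{proof}

\subsection{The reduced energy}
Let $\cS(P)$ be the dislocated surface given by this solution, and let $E(P)=\cF(\cS(P))$.

By \eqref{outer}, $\cF$ is stationary at $\cS(P)$ under the variations of $h^\pm$ and $a_j^\pm$ used in \eqref{S}. Also, $D\cF^\pm(u^\pm)$ vanishes on $D(p_j,d/4)$, so the subtracted term in \eqref{I} is zero. Thus the graphs and the cores solve elliptic equations with smooth coefficients, with the natural boundary condition on $\partial\Sigma$. Hence they are smooth. Up to tangential terms, every variation of $\cS(P)$ is a sum of variations of these two kinds. Therefore, for any variation in which the $\tau_j$ in \eqref{height} and \eqref{func} are held fixed,
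\begin{equation}\label{var}
D\cF=\sum_j\tau_j\sum_{i=1}^3\lambda_{j,i}\int\psi_i\,\xi_j\,dt\,d\theta,
\end{equation}
where the velocity of the $j$-th core is $\xi_j\bn$ plus a tangent field.

\begin{proposition}\label{pro:reduced}
The function $E$ satisfies the hypotheses of Proposition \ref{pro:max}. If $P$ is an interior local maximum of $E$, then $J_j=0$ and $\lambda_j=0$ for all $j$.
\end{proposition}

\begin{proof}
By construction, $E$ does not depend on the points of zero flux. If $P_l\to P$, the outer and inner solutions subconverge locally in $C^1$. By Lemma \ref{lem:source}, the necks whose flux tends to zero disappear from \eqref{outer}. By uniqueness, the limit is the solution for $P$. For a disappearing neck, the core and $W$ contribute nothing in the limit, and $w^\pm\to0$ uniformly and in $H^1$, with bounded gradient. So $E$ is continuous.

Now let $P'$ be near $P$, where only points of positive flux and their fluxes vary. Choose diffeomorphisms of $\Sigma$, smooth in $P'$ and supported in the disks $D(p_j,1.4d)$, that send $\exp_{p_j}(\tau_j\xi)$ to $\exp_{p_j'}(\tau_j'\xi)$ for $\tau_j|\xi|\le1.2d$. Here tangent planes are identified by parallel transport. After pulling $u^\pm$ back by these maps, $P'$ enters \eqref{inner} and \eqref{outer} only through smooth coefficients. By the implicit function theorem, the solutions and $E$ are $C^1$ in $P'$.

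We apply \eqref{var} to three variations. In the first two, the derivatives of the inner solutions $v$ do not contribute, by the orthogonality conditions in \eqref{inner}. Note that the matrix $\int\psi_iN_k$ is diagonal, with positive entries $b_i$.

First we vary $\tau_j$. The dilation of the core gives $\xi_j=\langle Y,N\rangle+O(s)$, and $\langle Y,N\rangle$ is orthogonal to each $\psi_i$ by symmetry. The derivative of \eqref{height} in $\tau_j$ is $O(|J_j|/\tau_j)$, on a region of area $O(\tau_j^2)$. Since $|J_j|\lesssim\Lambda F$, we have $\partial_\tau W=2\pi J_j(1+O(A\Lambda F))$. Hence
\begin{equation}\label{d1}
\partial_{\tau_j}E=2\pi J_j+O(s)\big(|J_j|+\tau_j|\lambda_j|\big).
\end{equation}
Next we move $p_j$ in the coordinate direction $i\in\{1,2\}$. Then $\xi_j=N_i+O(s)$, and
\begin{equation}\label{d2}
\partial_{p_{j,i}}E=\tau_j\big(b_i\lambda_{j,i}+O(s)|\lambda_j|\big).
\end{equation}
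Finally, we translate the core by $\epsilon$ in the variable $k$, subtract $\epsilon$ from both $a_j^\pm$, and keep the graphs fixed. This changes $\cF$ only through the last term of \eqref{height}, at a rate $O(\tau_j|J_j|)$. Here $\xi_j=N_3+O(s)$, so
\begin{equation}\label{d3}
|\lambda_{j,3}|\lesssim|J_j|+s|\lambda_j| .
\end{equation}

From \eqref{d1}, \eqref{J}, \eqref{accuracy}, \eqref{value} and Lemma \ref{lem:model}(2) we get
$$|\partial_{\tau_j}(E-\cE)|\lesssim\big(n^{-8c}+s\Lambda+AF\big)F,$$
which implies \eqref{hyp}. At an interior maximum, the left-hand sides of \eqref{d1} and \eqref{d2} vanish. Then \eqref{d2} and \eqref{d3} give $|\lambda_j|\lesssim|J_j|$, while \eqref{d1} gives $|J_j|\lesssim s\tau_j|\lambda_j|$. So both are zero.
\end{proof}

\subsection{Embedded CMC surfaces}
We can now prove Theorem \ref{th:main}. By Lemma \ref{lem:nonempty}, $E$ has a maximum point $P$ on $\cP$. By Proposition \ref{pro:max} it is interior, and all its $n$ fluxes are comparable to $1/n$. By Proposition \ref{pro:reduced}, all the dislocations and multipliers vanish. So $\Sigma_n=\cS(P)$ is a smooth compact immersed surface in $M$. By \eqref{var}, it is stationary for area minus $2H$ times volume, with its boundary free on $\partial M$. Thus it has constant mean curvature $H$ and meets $\partial M$ orthogonally. It meets $\partial M$ only over $\partial\Sigma$, by our choice of coordinates. This proves (2), (3) and (4).

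We next prove embeddedness. We now have $F\lesssim\bar\tau$, so $s\lesssim n^{-1/2+4c}$, and $\|\varphi\|_\infty=o(1/n)$ by \eqref{accuracy}. Over $D(p_j,\Lambda\tau_j)$ the function $\phi$ in \eqref{core} is $O(s\Lambda)$ in $C^1$. So this part of $\Sigma_n$ is a small perturbation of a piece of catenoid, and it is embedded. On its boundary,
$$\tfrac12(h^+-h^-)=\tau_j\big(\log(2\Lambda)+o(1)\big).$$
Outside these disks, \eqref{graphs} gives
$$\tfrac12(h^+-h^-)=f_0+o(1/n),\qquad f_0:=f_P+\sum_j\sigma_j\Gamma_{p_j}.$$
There $\Delta f_0=-2H+O(1/n)<0$, by \eqref{gam} and \eqref{EL}, and $f_0$ satisfies the Neumann condition on $\partial\Sigma$. So $f_0$ attains its minimum on one of the circles $r=\Lambda\tau_j$, where it is at least $1/(Cn)$. Hence $h^+>h^-$ everywhere outside the disks, and (1) follows.

The heights of $\Sigma_n$ tend uniformly to zero. Moreover, $u^\pm\to0$ in $C^1$, the cores have total area $O(1/n)$, and $\sum_j\int|\nabla w_j^\pm|^2\to0$. This gives (5), and completes the proof of Theorem \ref{th:main}. \qed

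\begin{proof}[Proof of Corollary \ref{cor:convex}]
A plane of symmetry cuts a smooth convex body in a free boundary disk that is a mirror. Theorem \ref{th:main} then gives surfaces of genus $n-1$ with two boundary components. This covers the ball.

Now consider the smooth strictly convex bodies that contain a nondegenerate embedded free boundary minimal disk. Theorem \ref{th:main} applies to them, and they form an open set by the implicit function theorem. We show that this set is dense. By Gr\"uter and Jost \cite{GJ}, every smooth strictly convex body $\Omega$ contains an embedded free boundary minimal disk $\Sigma$. Replace $\partial\Omega$ by the normal graph of $t$ times a fixed smooth function that equals $\dist(\cdot,\partial\Sigma)^2$ near $\partial\Sigma$. The disk still has free boundary, and its second variation changes by a nonzero multiple of $t\int_{\partial\Sigma}u^2$. By unique continuation, no eigenfunction vanishes identically on $\partial\Sigma$. So the eigenvalues are strictly monotone in $t$, and $\Sigma$ is nondegenerate for all small $t\ne0$.
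\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:closed}]
Consider the metrics that admit a nondegenerate closed embedded two-sided minimal surface. They form an open set, by the implicit function theorem. By White \cite{Wh}, the bumpy metrics, for which all closed immersed minimal surfaces are nondegenerate, are dense. By Zhou \cite{Z1}, every bumpy metric on a closed $3$-manifold admits a closed embedded two-sided minimal surface. So our set is dense. For each of its metrics and each $H>0$, Theorem \ref{th:main} gives embedded surfaces of Euler characteristic $2\chi(\Sigma)-2n$ for all large $n$.
\end{proof}

\section{Discussion of the examples}\label{sec:6}

The mean curvature vector of $\Sigma_n$ points into the thin region between its sheets. The pressure pushes the sheets apart and the necks hold them together, with total flux close to $2H|\Sigma|$. This balance takes place at the scale $n^{-1/2}$, where the ambient curvature is negligible. That is why the Morse index of $\Sigma$ plays no role, and why the construction needs $H>0$.

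We have not removed the hypothesis on $\Sigma$, so the existence of infinitely many solutions for \emph{every} metric, or in \emph{every} convex body, is not proved here. Nondegeneracy is used only once, to solve for the mean height $m$ in Proposition \ref{pro:outer}. Without it one would have to combine the maximization over the necks with a problem of a different variational type on the kernel of $\cL$.

Our surfaces in $\B^3$ have large genus and two boundary components, so they do not bear on the questions about annuli raised in \cite{CFM}. In view of Corollary \ref{cor:convex} and of \cite{KKMS}, we ask: \emph{given $H>0$, which compact orientable surfaces with boundary occur as embedded solutions to the partitioning problem in $\B^3$ with mean curvature $H$?}

\end{document}
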